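# Localization at every disorder for long-range chains, and the transition in power-law random band matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a one-dimensional random operator with real symmetric convolution hopping has pure point spectrum at every disorder strength, provided the hopping across a cut is trace class with a logarithmic margin. This gives localization for the critical capacitance operator. After an inversion, it also gives localization for the hopping $|n|^{-r}$ for every $r>0$. For independent random hopping of size $|n|^{-r}$ we prove a transition at $r=1$, for every bandwidth.

## 1. Results

Let $V$ be multiplication on $\ell^2(\mathbb Z)$ by i.i.d. real variables $V_x$ with a bounded density. The disorder may be arbitrarily weak. Write $\langle x\rangle=1+|x|$. An operator is *$q$-localized* if it has an orthonormal eigenbasis with $\sum_x\langle x\rangle^q|\psi(x)|^2<\infty$. Thus $0$-localized means pure point.

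### Known results

For hopping of size $|n|^{-r}$, resonance counting [A, L] suggests the threshold $r=1$. Localization for $r>1$ is known at large disorder [AM, JS2]. At arbitrary disorder, the best results I know are these.

- Jakšić and Molchanov [JM] excluded absolutely continuous spectrum for $r>4$ and proved pure point spectrum for $r>8$.
- Jiang and Shi [JS1] treated the kernel $|n|^{-r}$ with uniformly distributed disorder and $r>3/2$. They proved $q$-localization for $q<2r-3$. For $1<r<3/2$, extended band-edge states have been predicted from studies of finite chains [R].
- Ammari and Qiu [AQ] excluded absolutely continuous spectrum for the random capacitance operator, whose kernel decays like $1/(|n|\log^2|n|)$. Their result holds at low energy, or at all energies for reflection-symmetric resonators. They left pure point spectrum open.
- For power-law random band matrices, a transition at $r=1$ was predicted in [MF]. Fan, Yang and Yin [FYY] proved lower bounds on the localization length. A hierarchical analogue was treated in [vSW].

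### New results

**Theorem 1.** Let $T=(t_{x-y})$ be a bounded operator with real even kernel. Let $e_m$ be the $L^1$ distance from its Fourier symbol to the trigonometric polynomials of degree at most $m$. Assume that, for some $\beta>1$,
$$e_m\le \frac{C}{m\log^\beta m}\qquad(m\ge2).\tag{1}$$
Then each of the following operators $H$ almost surely has pure point spectrum:

- (i) $T+V$;
- (ii) $VTV$, if $V_0$ takes values in a compact subset of $(0,\infty)$;
- (iii) $V-T^{-1}$, if $T$ is injective and $V_0$ is bounded.

If $e_m\le Cm^{-1-a}$ with $a>0$, then (i) and (iii) are almost surely $q$-localized for every $q<a$.

By Peller's theorem [P], the hopping across a cut is trace class exactly when $\sum e_m<\infty$. Condition (1) is only logarithmically stronger.

**Corollary 2.** The following hold almost surely.

- (a) The Anderson model with hopping $|x-y|^{-r}$ has pure point spectrum for **every $r>0$**. It is $q$-localized for $q<|r-1|$. For $r\le1$ the hopping is defined as a Fourier multiplier, and $V_0$ is assumed bounded.
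- (b) The fractional Anderson model $(-\Delta)^s+V$ has pure point spectrum for every $s\in(0,1)$.
- (c) The operators (i) and (ii) have pure point spectrum for every real even kernel $t_n\to0$ satisfying, for some $\beta>1$ and all $n\ge2$, either
$$|t_{n+1}-t_n|\le Cn^{-2}\log^{-\beta}n\qquad\text{or}\qquad |t_n|\le Cn^{-3/2}\log^{-\beta}n.$$

By [AQ, Proposition 4.5], the capacitance kernel satisfies the first condition in (c) with $\beta=2$, for every connected $C^{2,\eta}$ resonator. So the random capacitance operator has pure point spectrum at all energies, with no symmetry assumption. This answers both questions in the conclusion of [AQ].

Now let $\sigma_n\ge0$ with $\sum\sigma_n^2<\infty$. Let $\xi_{xy}$, $x<y$, be i.i.d. real or complex variables, independent of $V$, with $\xi\overset{d}{=}-\xi$ and $\mathbb E|\xi|^2=1$. Put
$$H_{xx}=V_x,\qquad H_{xy}=\overline{H_{yx}}=\sigma_{y-x}\,\xi_{xy}.$$

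**Theorem 3.** Almost surely, $H$ is essentially self-adjoint on finitely supported vectors, and the following hold.

- (a) If $\sigma_n\le Cn^{-r}$ with $r>1$, and $0$ lies in the support of $\xi$, then $H$ is $q$-localized for some $q>0$.
- (b) If $\sum\sigma_n=\infty$, and the density of $V_0$ is continuous and everywhere positive, then $H$ has no eigenvalues. This part also holds on $\mathbb Z^d$, ordered lexicographically.

In particular, for every bandwidth $W$, the Gaussian matrix with $\sigma_n=(1+n/W)^{-r}$ has pure point spectrum for $r>1$ and purely continuous spectrum for $1/2<r\le1$.

Part (b) and Fubini's theorem also give fixed signs for which the hopping $\pm\lambda|x-y|^{-d}$, with Gaussian $V$, almost surely has no eigenvalues for every rational $\lambda>0$. This is an example of the kind conjectured in [JS2, §1.1]. Its hopping operator is unbounded.

We do not treat arbitrary irregular deterministic kernels with $1<r\le3/2$. Nor do we optimize $q$: for $r>2$ the exponent of [JS1] is better.

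### Method

Section 2 shows that a transport bound of the size predicted by Fermi's golden rule forces point spectrum. We obtain that bound in two steps. First we construct barriers that block the short hops almost completely. Then we treat the long hops perturbatively, using the independence of the two sides of a barrier.

Trace-class cuts come from [SS, AQ], and the induction on scales follows the pattern of [FS]. The inversion in (iii) is suggested by the physics papers [DK, NKK].

## 2. A criterion for point spectrum

Fix a compact interval $\mathcal I$, not containing $0$ in case (ii). Write $z=E+i\eta$ with $0<\eta\le1$, and $G=(H-z)^{-1}$. Let $\mu_{xy}$ be the spectral measures of $H$. The norms $\|\cdot\|,\|\cdot\|_1,\|\cdot\|_2$ are the operator, trace and Hilbert–Schmidt norms. Constants never depend on $z$ or on the scale.

All our models are stationary. For $E\in\mathcal I$ they satisfy the Wegner and Minami estimates
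$$\mathbb E_x\operatorname{Im}G_{xx}\le C,\tag{W}$$
$$\mathbb E\big[\operatorname{Im}G_{xx}\operatorname{Im}G_{yy}-|(\operatorname{Im}G)_{xy}|^2\big]\le C,\tag{M}$$
where $\mathbb E_x$ integrates over $V_x$ only. For additive disorder these hold with any self-adjoint background independent of $V_x,V_y$ [Mi, GV]. Estimate (W) also allows an absorbing background, since it only uses $G_{xx}=(V_x-\zeta)^{-1}$ with $\operatorname{Im}\zeta>0$.

In case (ii), $G=V^{-1}RV^{-1}$ with $R=(T-zV^{-2})^{-1}$. Put $\widehat G=(T-EV^{-2}-i\eta)^{-1}$. The resolvent identity gives $\|R\phi\|\le C\|\widehat G\phi\|$, hence $\operatorname{Im}R\le C\operatorname{Im}\widehat G$. The variables $EV_x^{-2}$ have bounded density, and the determinant is monotone on positive matrices. So (W) and (M) follow from the additive case.

For $L=2^k$ set $I=[-L,L)$ and $J=[-9L,9L)\setminus[-3L,3L)$. By stationarity,
$$p_k(z):=\eta\sum_{4L\le|y|<8L}\mathbb E|G_{y0}(z)|^2\le\frac\eta L\,\mathbb E\|1_JG1_I\|_2^2.\tag{2}$$

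**Proposition 4.** Let $q\ge0$, and let $b_k\ge0$ be measurable functions on $\mathcal I$. Suppose that for almost every $E$ we have $\sum_k2^{qk}b_k(E)<\infty$ and, for all large $k$,
$$p_k(E+i\eta)\le b_k(E)+\frac{b_k(E)^2}{2^k\eta}\qquad(0<\eta\le1).\tag{3}$$
Then almost surely the part of $H$ with spectrum in the interior of $\mathcal I$ is $q$-localized.

*Proof.* **Step 1: comparing two values of $\eta$.** Let $\Delta$ be an interval of length $\eta$, and let $z=E_0+i\eta$ with $E_0\in\Delta\cap\mathcal I$. For $w=E+i\epsilon$ with $E\in\Delta$ and $\epsilon\le\eta$, use
$$G(w)=G(z)+(w-z)G(z)^2+(w-z)^2G(z)G(w)G(z).$$
We have $\eta\|G(z)\delta_x\|^2=\eta\|G(z)^*\delta_x\|^2=\operatorname{Im}G_{xx}(z)$ and $\epsilon\int_{\mathbb R}\|G(w)\phi\|^2dE=\pi\|\phi\|^2$. Hence
$$\frac\epsilon\eta\int_\Delta|G_{y0}(w)|^2dE\le C\eta\big(|G_{y0}(z)|^2+\operatorname{Im}G_{00}(z)\operatorname{Im}G_{yy}(z)\big).$$
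Sum over $y$, and use (M) and stationarity:
$$\frac1{|\Delta|}\int_\Delta p_k(E+i\epsilon)\,dE\le C\big(L\eta+p_k(z)\big).\tag{4}$$
If $\epsilon=\eta$, the same bound holds pointwise on $\Delta$, because $\|G(w)\|\le1/\eta$.

**Step 2: a stopping argument.** Choose $\mathcal E\subset\mathcal I$ of nearly full measure on which $\sum2^{qk}b_k\le K$ and (3) holds for all $k\ge k_0$. By Lebesgue's density theorem and Egorov's theorem, there are a compact set $\mathcal F\subset\mathcal E\cap\operatorname{int}\mathcal I$ of nearly full measure and a dyadic $\eta_0\le 1$ with the following property. Every dyadic interval $\Delta$ of length at most $\eta_0$ that meets $\mathcal F$ has $|\Delta\cap\mathcal E|\ge|\Delta|/2$.

We claim that, for $k\ge k_0$ with $L\eta_0>K$ and for dyadic $\epsilon<\eta_0$,
$$\int_{\mathcal F}p_k(E+i\epsilon)\,dE\le C\int_{\mathcal E}b_k.\tag{5}$$
Put $\bar b(\Delta)=|\Delta|^{-1}\int_{\Delta\cap\mathcal E}b_k$. Start with the dyadic intervals of length $\eta_0$ and bisect repeatedly, discarding those that miss $\mathcal F$. Stop when $\bar b(\Delta)\ge L|\Delta|$ or $|\Delta|=\epsilon$.

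A stopped interval has an unstopped parent, so $\bar b(\Delta)\le4L|\Delta|$. It therefore contains $E_0\in\mathcal E$ with $b_k(E_0)\le8L|\Delta|$. By (3), the right side of (4) is then at most $CL|\Delta|$.

If $\bar b(\Delta)\ge L|\Delta|$, this gives $\int_\Delta p_k\le C\int_{\Delta\cap\mathcal E}b_k$. If $|\Delta|=\epsilon$, then on $\Delta\cap\mathcal E$,
$$p_k(E+i\epsilon)\le\min\{CL\epsilon,\ b_k+b_k^2/(L\epsilon)\}\le Cb_k.$$
This proves (5).

**Step 3: letting $\epsilon\to0$.** By (W), $\mathbb E\mu_{00}$ has bounded density in $\operatorname{int}\mathcal I$. Therefore
$$\sum_y\frac\epsilon\pi\int_{\mathcal F}\mathbb E|G_{y0}(E+i\epsilon)|^2dE=\frac1\pi\int_{\mathcal F}\mathbb E\operatorname{Im}G_{00}\,dE\longrightarrow\mathbb E\mu_{00}(\mathcal F).$$
For fixed $y$, the part of $\mu_{y0}$ outside the compact set $\mathcal F$ contributes nothing in the limit, by Minkowski's inequality and dominated convergence. By Wiener's theorem, the upper limit of the $y$-th term is therefore at most
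$$a_y:=\mathbb E\sum_{\lambda\in\mathcal F}|\mu_{y0}(\{\lambda\})|^2.$$
Since $\sum_ya_y=\mathbb E\mu^{\rm pp}_{00}(\mathcal F)$, estimate (5) gives, for large $k$,
$$\mathbb E\mu_{00}^{\rm cont}(\mathcal F)+\sum_{|y|\ge2^{k+2}}a_y\le C\sum_{j\ge k}\int_{\mathcal E}b_j.$$
Hence $\mu_{00}^{\rm cont}(\mathcal F)=0$ almost surely, and $\sum\langle y\rangle^qa_y<\infty$.

Exhaust $\mathcal I$, up to a null set, by such sets $\mathcal F$, and use stationarity. The spectrum in $\operatorname{int}\mathcal I$ is pure point, and all vectors $1_{\{\lambda\}}(H)\delta_x$ there have finite $q$-th moment. Gram–Schmidt in each eigenspace finishes the proof. ∎

**Lemma 5.** For any event $\mathcal N$, with $b=\mathbb P(\mathcal N)^{1/3}$,
$$\frac\eta L\,\mathbb E\big[\|G1_I\|_2^2;\mathcal N\big]\le C\Big(b+\frac{b^2}{L\eta}\Big).$$

*Proof.* Let $\theta=L\eta$ and $X=\eta1_I(\operatorname{Im}G)1_I$, so $0\le X\le1$. By (M) and (W),
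$$\mathbb E(\operatorname{tr}X)^2\le C\theta^2+\mathbb E\operatorname{tr}X^2\le C(\theta^2+\theta).$$
The left side of the lemma equals $\theta^{-1}\mathbb E[\operatorname{tr}X;\mathcal N]$. By Cauchy–Schwarz it is at most $Cb^{3/2}(1+\theta^{-1/2})\le C(b+b^2/\theta)$. ∎

## 3. Proof of Theorem 1

Under (1), put $\Phi_k=k$ and $q=0$. For the last assertion of the theorem, fix $0<q<a$ and put $\Phi_k=2^{qk}$ and $\beta=a/q$. In both cases $\beta>1$ and $e_{2^k}\le C2^{-k}\Phi_k^{-\beta}$. Let $\nu=dE\otimes\mathbb P$, with $E\in\mathcal I$.

### 3.1 Maximal estimates

Define diagonal operators $D$ and $S$ as follows.

| Case | $D$ | $S$ |
|---|---|---|
| (i) | $z-V$ | $1$ |
| (ii) | $zV^{-2}$ | $V^{-1}$ |
| (iii) | $(V-z)^{-1}$ | $(V-z)^{-1}$ |

Then $\operatorname{Im}D=\eta S^*S$. With $R=(T-D)^{-1}$, we have $G=SRS$ in cases (i) and (ii), and $G=D+SRS$ in case (iii).

For any bounded real symmetric $T'$, the operator $R'=(T'-D)^{-1}$ is holomorphic in the upper half-plane and equals its transpose. Also $\|R'(i)\|\le C$ and $\operatorname{Im}R'=\eta R'^*S^*SR'$. Write
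$$\|F\|_*=\sup_{0<\eta\le1}\|F(E+i\eta)\|.$$
Part (b) below is a maximal version of a known weak-$L^1$ bound; compare [AE, Lemma 3.1].

**Lemma 6.** Let $X,Y$ be Hilbert–Schmidt. Uniformly in $T'$ and $V$:

- (a) $\|XR'Y\|_*\le(1+\|XR'X^*\|_*)f$, for a function $f$ with $\int_{\mathcal I}f^2dE\le C\|Y\|_2^2$.
- (b) $|\{E\in\mathcal I:\|XR'Y\|_*>\lambda\}|\le C\|X\|_2\|Y\|_2/\lambda$.
- (c) If $h$ is $\eta\|SR'Y\|_2^2$ or its expectation, then $|\{E\in\mathcal I:\sup_\eta h>\lambda\}|\le C\|Y\|_2^2/\lambda$.

*Proof.* Let $\widetilde R=(T'-D-iX^*X)^{-1}$. Then $\operatorname{Im}\widetilde R\ge\widetilde R^*X^*X\widetilde R$, so
$$\|X\widetilde RY\|_2^2\le\operatorname{tr}Y^*(\operatorname{Im}\widetilde R)Y.$$
The right side is harmonic, and is at most $C\|Y\|_2^2$ at $z=i$. After a conformal map to the disc, $X\widetilde RY$ is thus a Hilbert-space-valued $H^2$ function. The Hardy–Littlewood theorem gives $\int_{\mathcal I} f^2\le C\|Y\|_2^2$ for $f=\|X\widetilde RY\|_*$. Now (a) follows from
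$$XR'Y=(1-iXR'X^*)X\widetilde RY.$$

For $Y=X^*$, this identity shows that $f\le1/2$ implies $\|XR'X^*\|_*\le1$. So $|\{\|XR'X^*\|_*>1\}|\le C\|X\|_2^2$. For (b), normalize $\|X\|_2=\|Y\|_2=1$ and apply this bound to $\lambda^{-1/2}(X^*X+YY^*)^{1/2}$.

In (c), $h$ is nonnegative and harmonic with $h(i)\le C\|Y\|_2^2$. The weak-type maximal inequality applies. ∎

### 3.2 Cuts and barriers

For $k\ge1$, let $T^{(k)}$ have as its symbol a real even best $L^1$ approximation of degree at most $2^k$. Put $T^{(0)}=0$ and $T_j=T^{(j)}-T^{(j-1)}$. Writing $T_j$ as an integral of rank-one plane-wave matrices gives, for finite sets $\Lambda,\Lambda'$,
$$\|1_\Lambda T_j1_{\Lambda'}\|_1\le C2^{-j}\Phi_j^{-\beta}\sqrt{|\Lambda||\Lambda'|}.\tag{6}$$

Let $P_c=1_{(-\infty,c)}$ and define the real symmetric operators
$$A_{c,k}=\Big(\sum_{j\le k}\big|[T_j,P_c]\big|\Big)^{1/2},\qquad A_c=A_{c,\infty}.$$
By (6), $\|A_c\|_2\le C$. The operator $A_{c,k}$ is supported in $[c-2^k,c+2^k)$. Since $A_{c,k}^2\le A_c^2$, replacing $A_{c,k}$ by $A_c$ at either end of a product can only increase its norm.

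If $A\ge0$ and $\pm F\le A^2$, then $F=AUA$ with $\|U\|\le1$. Thus $[T^{(k)},P_c]$, and also the part of $T^{(k)}$ that crosses $c$, have the form $A_{c,k}UA_{c,k}$ with $\|U\|\le1$.

Given a window $Q=[-N,N)$ with $N\ge2^k$, put
$$\Gamma_k=(T-T^{(k)})-1_{Q^c}(T-T^{(k)})1_{Q^c},\qquad R_k=(T-\Gamma_k-D)^{-1}.$$
The rows and columns of $T-\Gamma_k$ indexed by $Q$ are those of $T^{(k)}$. By (6),
$$\|\Gamma_k\|_1\le C\sum_{j>k}2^{-j}\Phi_j^{-\beta}\sqrt{N(N+2^j)}\le CN2^{-k}\Phi_k^{-\beta}.\tag{7}$$

Call $u$ a *$k$-solution on $\Lambda$* if $(T^{(k)}-D)u=0$ on $\Lambda$. If $\Lambda=[c_-,c_+)\subset Q$, then $1_\Lambda u=R_k[T^{(k)},P_{c_+}-P_{c_-}]u$. Hence, whenever $X=X1_\Lambda$,
$$\|Xu\|\le\sum_{c=c_\pm}\|XR_kA_{c,k}\|\,\|A_{c,k}u\|.\tag{8}$$

Let $\ell_k=2^{k+2}$. At a given $E$, call $c$ *$(k,\delta)$-good* if, for every $\eta\in(0,1]$, every $k$-solution on $[c-\ell_k,c+\ell_k)$ satisfies
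$$\|A_{c,k}u\|\le\delta\max_\pm\|A_{c\pm\ell_k,k}u\|.$$
This condition involves only $E$ and the values of $V$ in that interval. It is semialgebraic, hence measurable.

Fix $\gamma=(\beta-1)/4$, an integer $n$ with $(n-1)\gamma>12\beta$, and $\alpha=1/(4n)$. For $c\in\ell_k\mathbb Z$, call $[c-n\ell_k,c+n\ell_k)$ a *$(k,\delta)$-barrier* if $c+i\ell_k$ is $(k,\delta)$-good for all $|i|<n$. Iterating the definition, every $k$-solution $u\in\ell^2$ on a barrier satisfies
$$\|A_{c,k}u\|\le\delta^n\max_{|i|\le n}\|A_{c+i\ell_k}u\|.\tag{9}$$

Suppose goodness fails with probability at most $\alpha$. Then each candidate interval is a barrier with probability at least $1/2$. By independence, an interval of length at least $2nM\ell_k$ with endpoints in $\ell_k\mathbb Z$ contains a barrier with probability at least $1-2^{-M}$.

**Lemma 7.** Let $Q\supset[-\ell_k,\ell_k)$. Let $B\ge0$ and $\Gamma$ be real symmetric, with $|\Gamma_k|\le B^2$ and $|\Gamma|\le B^2$. Put $R'=(T-\Gamma-D)^{-1}$. If $\|BRB\|_*\le1/2$, then $0$ is $(k,\delta)$-good with
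$$\delta=\sum_{c=\pm\ell_k}\Big(\|A_{0,k}R'A_{c,k}\|_*+4\|A_0RB\|_*\|A_cRB\|_*\Big).$$

*Proof.* Write $\Gamma=BUB$ with $\|U\|\le1$. Then
$$R'-R=RB\,U(1-BRBU)^{-1}BR.\tag{10}$$
By transposition, $\|BRA_c\|=\|A_cRB\|$. So $\|A_0(R'-R)A_c\|\le2\|A_0RB\|\|A_cRB\|$. The same holds with $R_k$ in place of $R'$. Apply (8) with $X=A_{0,k}$. ∎

### 3.3 The initial scale

**Proposition 8.** For each $\delta>0$, $\nu(0\text{ is not }(k,\delta)\text{-good})\to0$ as $k\to\infty$.

*Proof.* Fix $x$. Replace $V_y$ by an independent copy. This changes $d=D_{yy}$ to $d'$ and $R$ to $R^y$. The rank-one formula and $R_{xy}=R_{yx}$ give
$$R_{xy}^2=(R^y_{xx}-R_{xx})\big((d'-d)^{-1}-R_{yy}\big).\tag{11}$$

The function $R_{xx}$ is Herglotz. So for almost every $E$, the map $\eta\mapsto R_{xx}(E+i\eta)$ is almost surely an element of $C[0,1]$. Any random element of this separable space is a limit in probability of functions of finitely many potentials. Resampling preserves the law of $V$, so $\|R^y_{xx}-R_{xx}\|_*\to0$ in probability as $|y|\to\infty$.

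The supremum over $\eta$ of the second factor in (11) is almost surely finite, and its law does not depend on $y$. Hence $\|R_{xy}\|_*\to0$ in $\nu$-measure.

Approximate $A_0$ in Hilbert–Schmidt norm by finite matrices, and control the error by Lemma 6(b). By stationarity, $\|A_0RA_c\|_*\to0$ in measure as $|c|\to\infty$. Now use Lemma 7 with $N=\ell_k$, $\Gamma=0$ and $B=|\Gamma_k|^{1/2}$. All terms containing $B$ tend to zero in measure, by (7) and Lemma 6(b). ∎

### 3.4 Induction on scales

**Proposition 9.** For almost every $E$ and all $k\ge k(E)$,
$$\mathbb P\big(0\text{ is not }(k,\Phi_k^{-\gamma})\text{-good}\big)\le\alpha.$$

*Proof.* Choose $M$ with $2^{1-M}\le\alpha/4$, and $m$ with $2^m\ge4nM$. Fix $\varepsilon>0$. By Lemma 6(b), there is $Z\ge1$ such that $\mathbb P(\|A_0RA_0\|_*>Z)\le\alpha/12$ outside an energy set of measure $\varepsilon$. Discard that set.

For integers $k\ge k_0\ge h$, put
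$$\delta_k=\Phi_{k-k_0+h}^{-2\gamma},\qquad K_k=\Phi_{k-k_0+h}^2.$$
If $h$ is large, then $4K_k^2\delta_k^n\le\delta_{k+m}/2$ for all $k\ge k_0$.

Assume that, at energy $E$, $(k,\delta_k)$-goodness fails with probability at most $\alpha$. Put $k'=k+m$, $\ell=\ell_{k'}$, $Q=[-2\ell,2\ell)$ and $B=(|\Gamma_k|+|\Gamma_{k'}|)^{1/2}$. By (7), $\|B\|_2^2\le C\Phi_k^{-\beta}$. Let $f$ be the maximum of the functions in Lemma 6(a) for $A_cRB$, $c\in\{0,\pm\ell\}$. Consider three conditions.

1. Each of $[-3\ell/4,-\ell/4)$ and $[\ell/4,3\ell/4)$ contains a $(k,\delta_k)$-barrier.
2. $\|A_cRA_c\|_*\le Z$ for $c\in\{0,\pm\ell\}$.
3. $\|BRB\|_*\le1/2$, $\;8(1+Z)^2f^2\le\delta_{k'}/2$, and $\|A_cR_kA_{c'}\|_*\le K_k$ for all $c,c'\in Q\cap\ell_k\mathbb Z$.

Suppose all three hold. For a unit vector $\phi$, the vector $u=R_kA_{\pm\ell,k'}\phi$ is a $k$-solution on $[-3\ell/4,3\ell/4)$. Apply (8) between the two barrier centres, and then (9). This gives $\|A_{0,k'}u\|\le2K_k^2\delta_k^n$. Lemma 7 at scale $k'$, with $\Gamma=\Gamma_k$, now shows that $0$ is $(k',\delta_{k'})$-good.

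Conditions 1 and 2 each fail with probability at most $\alpha/4$. By Lemma 6, condition 3 fails on a set of $\nu$-measure at most
$$C\big(K_k^{-1}+Z^2\Phi_k^{-\beta+2\gamma}\big).$$
Discard the energies at which it fails with probability greater than $\alpha/2$. At the remaining energies, the induction passes from $k$ to $k+m$.

Since $\beta-2\gamma>1$, the total measure discarded over all $k\ge k_0$ is below $\varepsilon$ if we take first $h$ and then $k_0$ large. For $k_0\le k<k_0+m$ we have $\delta_k\ge\Phi_{h+m}^{-2\gamma}$, independently of $k_0$. So for large $k_0$, Proposition 8 starts the induction outside a further set of measure $\varepsilon$.

Finally, $\delta_k\le\Phi_k^{-\gamma}$ for large $k$, and $\varepsilon$ was arbitrary. ∎

### 3.5 The transport bound

We verify (3). Let $k$ be large, $L=2^k$ and $\Phi=\Phi_k$. Put $K=\Phi^{3\beta}$ and $M=\lceil\log_2K\rceil$. Let $j$ be the largest integer with $2nM\ell_j\le L$. Then $L/2^j=\Phi^{o(1)}$ and $\Phi_j=\Phi^{1-o(1)}$.

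Take $Q=[-3L,3L)$, $B=|\Gamma_j|^{1/2}$ and $\delta=\Phi_j^{-\gamma}$. By (7) and the choice of $n$,
$$\|B\|_2^2\le\Phi^{-\beta+o(1)},\qquad\delta^n\le K^{-4}.\tag{12}$$

A *configuration* $\mathbf c$ consists of one point of $\ell_j\mathbb Z$ in each of the intervals
$$[-3L,-2L),\quad[-2L,-L),\quad[L,2L),\quad[2L,3L).$$
There are $\Phi^{o(1)}$ configurations. The inner two points bound a half-open interval $\Lambda_1$, and the outer two bound $\Lambda_2$. With $O=[-2L,2L)$,
$$I\subset\Lambda_1\subset O\subset\Lambda_2\subset J^c.$$
Define $R^{(i)}$ like $R_j$, but with all hopping between $\Lambda_i$ and its complement deleted.

**Exceptional events.**

- $\mathcal N_1$: one of the four intervals contains no $(j,\delta)$-barrier. By Proposition 9, $\mathbb P(\mathcal N_1)\le4/K$ for almost every $E$ and all large $k$.
- $\mathcal N_2$: for some configuration, $\|X^*R'Y\|_*>K$ or $\sup_\eta\eta\|SR'Y\|_2^2>K^2$. Here $R'$ ranges over $R_j,R^{(1)},R^{(2)}$. The operators $X,Y$ range over $B$, $1_OB$, $1_{O^c}B$ and the $A_c$ with $c\in\ell_j\mathbb Z$, $|c|\le3L$. By Lemma 6, $\nu(\mathcal N_2)\le\Phi^{-3\beta+o(1)}$.
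- $\mathcal B_{\mathbf c}=\{\|BR^{(2)}1_OB\|_*>1/8\}$. This event is independent of $V|_J$.
- $\mathcal B'_{\mathbf c}=\{\|BR^{(1)}1_{O^c}B\|_*>1/8\}$. This event is independent of $V|_I$.

Lemma 5 bounds the contributions of $\mathcal N_1$ and $\mathcal N_2$ to the right side of (2). For the other events, use
$$\eta\|1_JG1_I\|_2^2\le\min\Big\{\sum_{y\in J}\operatorname{Im}G_{yy},\ \sum_{x\in I}\operatorname{Im}G_{xx}\Big\}.$$
By independence and (W), they contribute at most $C\mathbb P(\mathcal B_{\mathbf c})$ and $C\mathbb P(\mathcal B'_{\mathbf c})$.

**The main term.** Suppose no exceptional event occurs, and choose $\mathbf c$ to consist of barrier centres. The resolvent identity reads
$$R_j-R^{(i)}=-\sum_{c\in\partial\Lambda_i}R^{(i)}A_{c,j}U_cA_{c,j}R_j,\qquad\|U_c\|\le1.\tag{13}$$
If $\phi$ vanishes on the barrier centred at $c$, then (9) applies to $R_j\phi$. Thus $B(R_j-R^{(2)})1_OB$ and $B(R_j-R^{(1)})1_{O^c}B$ have norm at most $CK^2\delta^n\le CK^{-2}$. It follows that $\|BR_jB\|\le1/2$.

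Put $Y_I=\sqrt\eta\,S1_I$ and $Y_J=\sqrt\eta\,S1_J$. By transposition, $\|A_cR_jY_I\|_2$ and $\|A_cR_jY_J\|_2$ are at most $K$ at all the grid points above. Apply (9) column by column in (13). This shows that
$$B(R_j-R^{(1)})Y_I,\qquad B(R_j-R^{(1)})Y_J,\qquad Y_J(R_j-R^{(1)})Y_I$$
have Hilbert–Schmidt norm at most $CK^{-2}$. Also $Y_JR^{(1)}Y_I=0$. Formula (10), with the roles of $R$ and $R_j$ exchanged, now gives
$$\eta\|1_JG1_I\|_2=\|Y_JRY_I\|_2\le2\|BR^{(1)}Y_J\|_2\,\|BR^{(1)}Y_I\|_2+C/K.$$

For each fixed $\mathbf c$, the two factors on the right are independent. One depends on $V$ outside $\Lambda_1$, and the other on $V$ inside it. Each has second moment at most
$$y_{\mathbf c}(E)=\sup_\eta\eta\,\mathbb E\|SR^{(1)}B\|_2^2.$$
Summing over configurations, the main term contributes at most $C(L\eta)^{-1}\big(K^{-2}+\sum_{\mathbf c}y_{\mathbf c}^2\big)$ to (2).

**Conclusion.** We have proved (3) with
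$$b_k=C\Big(\Phi^{-\beta}+\mathbb P(\mathcal N_2)^{1/3}+\sum_{\mathbf c}\big[\mathbb P(\mathcal B_{\mathbf c})+\mathbb P(\mathcal B'_{\mathbf c})+y_{\mathbf c}\big]\Big).$$
Fix $s\in(1/\beta,1)$. Lemma 6(b), Lemma 6(c), (12) and Hölder's inequality give
$$\int_{\mathcal I}b_k^s\,dE\le\Phi_k^{-s\beta+o(1)}.$$
For either choice of $\Phi_k$, it follows that $\sum_k(2^{qk}b_k)^s<\infty$ almost everywhere. Hence $\sum_k2^{qk}b_k<\infty$ almost everywhere, and Proposition 4 applies.

Let $\mathcal I$ range over countably many intervals. The point $0$, omitted in case (ii), carries no continuous spectrum. This proves Theorem 1. ∎

## 4. Proof of Corollary 2

Splitting the Fourier variable at $|\vartheta|=1/m$ and using Cauchy–Schwarz gives
$$\|\widehat f\|_{L^1}\le C\big(m^{-1/2}\|f\|_{\ell^2}+m^{1/2}\|f_{\cdot+1}-f\|_{\ell^2}\big).$$
Take $f_n=t_{\max(|n|,m)}$, so that $t-f$ is supported in $|n|<m$. The first condition in (c) then gives (1). For $t_n=|n|^{-r}$ with $r>1$, we get $e_m\le Cm^{-r}$. The second condition in (c) gives (1) because $e_m\le C(\sum_{|n|>m}t_n^2)^{1/2}$.

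Next let $u$ be a bounded even symbol, of class $C^2$ on the circle away from $0$, with $|\vartheta u'|+|\vartheta^2u''|\le\varphi(|\vartheta|)$. Then
$$\|u(\cdot+h)-2u+u(\cdot-h)\|_{L^1}\le C\int_0^{3h}\varphi+Ch^2\int_h^\pi\frac{\varphi(\vartheta)}{\vartheta^2}\,d\vartheta.$$
Indeed, subtract the constant $u(3h)$ on $|\vartheta|\le2h$, and use Taylor's formula elsewhere. By Jackson's theorem, $e_m$ is at most a constant times the supremum of the left side over $h\le1/m$. Therefore:

- $\varphi=C\log^{-2}(2\pi/\vartheta)$ gives (1) with $\beta=2$;
- $\varphi=C\vartheta^{1-r}$, with $0<r<1$, gives $e_m\le Cm^{r-2}$.

The first case includes $u=|2\sin(\vartheta/2)|^{2s}$, which proves (b).

Finally, let $T_r$ be the hopping $|n|^{-r}$ with $r\le1$. For $r=1$ its symbol is $-2\log|2\sin(\vartheta/2)|$. For $r<1$ the symbol is smooth away from $0$, and near $0$ it equals $2\Gamma(1-r)\sin(\pi r/2)|\vartheta|^{r-1}$ plus a smooth function.

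Choose $c_0$ with $T_r+c_0\ge1$, and put $T=-(T_r+c_0)^{-1}$. The symbol of $T$ falls under the first case if $r=1$, and under the second if $r<1$. Since $T_r+V=(V-c_0)-T^{-1}$, Theorem 1(iii) completes (a). ∎

## 5. Proof of Theorem 3

### 5.1 Self-adjointness

Let $\Pi$ project onto the orthogonal complement of the range of $H\pm i$ on finitely supported vectors. For a cube $\Lambda$, put $X=(H\pm i)1_\Lambda$. Since $X^*X\ge1_\Lambda$, the projection $\Pi_\Lambda$ onto its range has rank $|\Lambda|$ and satisfies $\Pi_\Lambda\le XX^*$. Hence
$$\operatorname{tr}1_\Lambda\Pi\le|\Lambda|-\operatorname{tr}1_\Lambda\Pi_\Lambda=\operatorname{tr}1_{\Lambda^c}\Pi_\Lambda\le\|1_{\Lambda^c}H1_\Lambda\|_2^2.$$
The last term has expectation $o(|\Lambda|)$. Stationarity gives $\mathbb E\Pi_{00}=0$, so $H$ is essentially self-adjoint.

In particular, finite-volume resolvents converge strongly to $G$. For part (a) we work in a large finite interval, with bounds uniform in its size.

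### 5.2 Two estimates

Fix $1<\rho<r$, and let $W_c$ be multiplication by $\langle x-c\rangle^{-\rho/2}$. In this subsection, $H_0$ is a finite Hermitian matrix with diagonal $V$ and off-diagonal part independent of $V$. Its resolvent is $G_0$.

**Lemma 10.** $\mathbb E\|W_cG_0W_{c'}\|_1^{1/2}\le C$, uniformly in $c,c'$ and $H_0$.

*Proof.* For finite sets $\Lambda,\Lambda'$, let $X^2=1_\Lambda/|\Lambda|+1_{\Lambda'}/|\Lambda'|$ and $F=XG_0X$. Put
$$\widetilde F=X(H_0-z-iX^2/\lambda)^{-1}X.$$
As in Lemma 6, $\|\widetilde F\|_2^2\le\lambda\operatorname{tr}\operatorname{Im}\widetilde F$. By (W), $\mathbb E\|\widetilde F\|_2^2\le C\lambda$.

Let $N_\lambda$ count the singular values of $F$ that are at least $\lambda$. Since $\widetilde F(1-iF/\lambda)=F$, the min–max principle gives $\widetilde F$ at least $N_\lambda$ singular values that are at least $\lambda/2$. Thus $\mathbb EN_\lambda\le\min(m,C/\lambda)$, where $m=|\Lambda|+|\Lambda'|$. Consequently
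$$\mathbb P(\|F\|_1>\lambda)\le\mathbb EN_\lambda+\frac1\lambda\int_0^\lambda\mathbb EN_t\,dt\le\frac{C\log(2+m\lambda)}\lambda.$$
Hence $\mathbb E\|1_\Lambda G_01_{\Lambda'}\|_1^{1/2}\le C(|\Lambda||\Lambda'|)^{1/4}\log(2m)$. Sum over dyadic shells around $c$ and $c'$. The sum converges because $\rho>1$. ∎

Let $\mathcal X$ be Hermitian, independent of $H_0$, with zero diagonal. Assume its entries above the diagonal are independent and centred, with second moments at most $\kappa^2$. Put $W=W_c$, $\Gamma=W\mathcal XW$ and $F=WG_0W$. The resolvent $G_1$ of $H_0+\Gamma$ satisfies
$$G_1\Gamma=G_0W\mathcal TW,\qquad G_1=G_0-G_0W\mathcal TWG_0,\qquad\mathcal T=\mathcal X(1+F\mathcal X)^{-1}.\tag{14}$$

**Lemma 11.** If $X,Y$ are determined by $H_0$, then with probability at least $1-C\kappa^{1/4}$,
$$\|X\mathcal TY\|_2\le\kappa^{1/2}\|X\|_2\|Y\|_2.$$

*Proof.* We may assume $\kappa\le1/16$. Factor $F=F_1F_2$ with $\|F_1\|_2^2=\|F_2\|_2^2=\|F\|_1$. Then
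$$\mathcal T=\mathcal X-\mathcal XF_1(1+F_2\mathcal XF_1)^{-1}F_2\mathcal X.$$
For fixed $X',Y'$, independence gives $\mathbb E\|X'\mathcal XY'\|_2^2\le2\kappa^2\|X'\|_2^2\|Y'\|_2^2$. By Lemma 10 and Markov's inequality, outside probability $C\kappa^{1/4}$ we have $\|F\|_1\le\kappa^{-1/2}$ and
$$\|X'\mathcal XY'\|_2\le\kappa^{3/4}\|X'\|_2\|Y'\|_2\qquad\big(X'\in\{X,F_2\},\ Y'\in\{Y,F_1\}\big).$$
Then $\|F_2\mathcal XF_1\|\le1/2$, and the claim follows from $\kappa^{3/4}+2\kappa\le\kappa^{1/2}$. ∎

### 5.3 Localization for $r>1$

Let $L=2^k$ be large, $n=k^2$ and $\ell=\lfloor L/(3k^4)\rfloor$. Restrict $H$ to an interval of length $(2n+1)\ell$ and delete all hops of length at least $\ell$. Call the interval *opaque* (at $z$) if the block of the resulting resolvent from its last $\ell$ sites to its first $\ell$ sites has norm at most $e^{-n/2}$.

**Lemma 12.** For large $k$, the interval $[0,(2n+1)\ell)$ is opaque with probability at least $1/4$.

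*Proof.* With $\kappa_m=Cm^{\rho-r}$, we have $\sigma_{y-x}\le\kappa_mW_c(x)W_c(y)$ whenever $x<c\le y$ and $y-x\ge m$. Fix a large $m_0$. Call $c$ *weak* if
$$|H_{xy}|\le\kappa_{m_0}W_c(x)W_c(y)\qquad(x<c\le y,\ y-x<m_0).$$
This has positive probability, because $0$ lies in the support of $\xi$. Cuts at least $m_0$ apart are independent. So with probability $1-o(1)$, each interval $[(2i-1)\ell,2i\ell)$, $1\le i\le n$, contains a weak cut. Let $c_i$ be the first one.

Condition on the absolute values of all hops shorter than $m_0$. This fixes the $c_i$ and leaves the hops independent and symmetric.

Put $c_0=0$, $c_{n+1}=(2n+1)\ell$ and $\Lambda_i=[c_{i-1},c_i)$. Each block has length at least $\ell$, so only consecutive blocks are coupled. Let $\Gamma_i$ be the coupling across $c_i$, and $G^{(i)}$ the resolvent on $[c_{i-1},c_{n+1})$. Then $U_i=1_{\Lambda_i}G^{(i)}1_{\Lambda_{n+1}}$ satisfies
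$$U_i=-1_{\Lambda_i}G^{(i)}\Gamma_iU_{i+1},$$
and $U_{i+1}$ is independent of $\Gamma_i$. Define
$$\zeta_i=\|W_{c_{i-1}}U_i\|_2\big/\|W_{c_i}U_{i+1}\|_2\qquad(0/0=0).$$

Apply (14) and Lemmas 10 and 11 to $\Gamma_i$, with $\kappa=\kappa_{m_0}$. They show that $\zeta_i\to0$ in probability as $m_0\to\infty$, uniformly in all other parameters.

We also need a uniform tail bound. Split $\Gamma_i$ into hops shorter than $m$ and the rest. The short part is $W_{c_i}\mathcal X^<W_{c_i}$ with $\mathbb E\|\mathcal X^<\|_2^2\le Cm^2$. Apply Lemma 11 to the long part, and let $G_0$ be the resolvent without that part. Outside probability $C\kappa_m^{1/4}$,
$$\zeta_i\le\|W_{c_{i-1}}G^{(i)}W_{c_i}\|\,\|\mathcal X^<\|+C\|W_{c_{i-1}}G_0W_{c_i}\|_2.$$
By Lemma 10, $\mathbb P(\zeta_i>Cm^3)\le Cm^{-\epsilon}$ for all $m$, with $C$ and $\epsilon>0$ independent of $m_0$.

These two estimates let us fix $m_0$ so that $\mathbb E(2+\log\zeta_i)_+\le1/2$. Markov's inequality, applied to the sum over $i$, gives $\prod_i\zeta_i\le e^{-n}$ with probability at least $1/2$. Removing the end weights and bounding $U_{n+1}$ by Lemma 10 costs a factor $L^C$, outside probability $o(1)$. Since $L^Ce^{-n}\le e^{-n/2}$, the lemma follows. ∎

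The interval $[0,L)$ contains $k^2$ disjoint candidate intervals. Outside probability $(3/4)^{k^2}$, one of them, $\Lambda$, is opaque.

Let $\Gamma$ consist of the hops with $x<L$, $y\ge0$ and $y-x\ge\ell$, together with their adjoints. Put $H'=H-\Gamma$, and denote its resolvents by $G'$. If $\Lambda_-$ and $\Lambda_+$ are the sites to the left and right of $\Lambda$, then $H'$ does not couple $\Lambda_-$ to $\Lambda_+$. Two resolvent identities give
$$1_{\Lambda_-}G'1_{\Lambda_+}=1_{\Lambda_-}G'_{\Lambda_-\cup\Lambda}\,\big(1_{\Lambda_-}H'G'_\Lambda H'1_{\Lambda_+}\big)\,G'1_{\Lambda_+}.$$
The bracket is supported in $[-L,2L)$ and involves only the small block of $G'_\Lambda$. Its two hopping factors have bounded mean-square Hilbert–Schmidt norm. By (W), each outer resolvent satisfies $\eta\,\mathbb E\|G'1_{[-L,2L)}\|_2^2\le CL$, and so does its adjoint. Markov's inequality and a union bound over the candidates give, outside probability $C/L$,
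$$\eta\|1_{(-\infty,0)}G'1_{[L,\infty)}\|_2\le L^Ce^{-n/2}\le1/L.$$

For the hops in $\Gamma$ we have $\langle x\rangle,\langle y\rangle\le L+|x-y|$. So Lemma 11 applies with $W=W_0$ and $\kappa=CL^\rho\ell^{-r}=L^{\rho-r+o(1)}$. Outside probability $C\kappa^{1/4}$,
$$\eta\|G-G'\|_2\le\kappa^{1/2}\operatorname{tr}W_0(\operatorname{Im}G')W_0.$$
The trace has bounded mean by (W).

The reflected matrix satisfies the same hypotheses. After translating, reflecting and passing to infinite volume, we obtain, for some $\epsilon>0$,
$$\mathbb P\big(\eta\|1_JG1_I\|_2>L^{-\epsilon}\big)\le L^{-\epsilon}.$$
By (2) and Lemma 5, estimate (3) holds with $b_k=C2^{-\epsilon k/3}$. Proposition 4 proves part (a). ∎

### 5.4 No eigenvalues when $\sum\sigma_y=\infty$

The idea is the resonance counting of [A, L]; see [AW] for a different rigorous form of it. Fix $E$ and put $s_x=\int(\lambda-E)^{-2}d\mu_{xx}(\lambda)$. Suppose that $\mathbb P(s_0<\infty)>0$.

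When $s_0<\infty$, the limit $G(E)\delta_0$ exists in $\ell^2$. In particular $G_{y0}(E)\to0$ as $|y|\to\infty$. If also $G_{00}(E)=0$, then $E$ is an eigenvalue of $H$ with the site $0$ removed. That has probability zero, by (W). Hence, for some $K$, the event
$$\mathcal S_x=\{s_x\le K,\ |G_{xx}(E)|\ge1/K,\ |V_x|\le K\}$$
has positive probability. By mixing, $\mathbb P(\mathcal S_0\cap\mathcal S_y)\to\mathbb P(\mathcal S_0)^2$.

Let $g(z)$ and $h$ be the $2\times2$ blocks of $G(z)$ and $H$ on $\{0,y\}$. By the Schur complement formula, $g(z)^{-1}=h-\Sigma(z)$, where $\Sigma$ is independent of $h$. On $\mathcal S_0\cap\mathcal S_y$ we have $\|g(z)-g(E)\|\le2K\eta$.

It follows that there are $c,K'>0$ such that, for all distant $y$, the following holds with probability at least $c$. The limit $\Sigma(E)$ exists and is Hermitian, and
$$\|\Sigma(E)\|\le K',\qquad\|\Sigma(z)-\Sigma(E)\|\le K'\eta\quad(\eta\le1/K').$$
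Take such a $y$ with $\sigma_y>0$, condition on such a $\Sigma$, and write
$$h-\Sigma(E)=\begin{pmatrix}a&\tau\\ \bar\tau&b\end{pmatrix}.$$
The variables $a,b,\tau$ are independent. The densities of $a$ and $b$ are bounded below on bounded sets, uniformly in $y$ and $\Sigma$. By the symmetry of $\xi$, we have $c\sigma_y\le|\tau|\le C$ with probability at least $c$.

Given such a $\tau$, and $\eta$ small compared with $\sigma_y$, the event
$$|\tau|\le a\le2|\tau|,\qquad\big|b-|\tau|^2/a\big|\le\eta$$
has probability at least $c|\tau|\eta$. On it, $|\det(h-\Sigma(z))|\le C|\tau|\eta$, so $|G_{y0}(z)|\ge c/\eta$. Therefore
$$\liminf_{\eta\to0}\eta\,\mathbb E|G_{y0}(z)|^2\ge c\,\sigma_y,$$
with $c$ independent of $y$. But $\sum_y\eta\,\mathbb E|G_{y0}|^2=\mathbb E\operatorname{Im}G_{00}\le C$. By Fatou's lemma, this contradicts $\sum\sigma_y=\infty$.

Thus, almost surely, $s_0=\infty$ for almost every $E$. By the Simon–Wolff theorem [SW], the spectral measure at $\delta_0$ then has no atoms for almost every value of the potential at $0$. Since $V_0$ has a density, $\mu_{00}$ almost surely has no atoms. Stationarity proves part (b). ∎
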